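\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb,enumerate,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\X}{{\mathcal X}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\nul}{nul}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[Periodic motions in an arbitrary field on the two-torus]{On the periodic motions of a charged particle\\ in an arbitrary magnetic field on the two-torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

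\begin{abstract}
We prove that every magnetic flow on the two-torus has infinitely many periodic orbits on almost every energy level. Asselle and Benedetti had obtained this for oscillating fields and energies below the Ta\u\i manov critical value. For non-exact fields and energies above that value, the orbits we find are contractible. They come from a version of the Conley conjecture which holds on almost every level of a Hamiltonian on $\T^2\times T^*\T$, with no convexity, contact or non-degeneracy assumption. In that generality exceptional levels do occur.
\end{abstract}

\maketitle

\section{Introduction}

Let $g$ be a Riemannian metric and $\sigma$ a $2$-form on the two-torus $\T^2$, both smooth. We orient $\T^2$ so that $\int_{\T^2}\sigma\geq0$. The \emph{magnetic flow} of $(g,\sigma)$ is the Hamiltonian flow on $T^*\T^2$ defined by
\[
E(q,p)=\tfrac12|p|_q^2,\qquad \omega_\sigma=dp\wedge dq+\pi^*\sigma .
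\]
The projections of its orbits to $\T^2$ are the \emph{magnetic geodesics}. Write $\sigma=f\mu_g$, where $\mu_g$ is the area form. Then the magnetic geodesics with energy $k>0$ are the curves with speed $\sqrt{2k}$ and geodesic curvature $-f/\sqrt{2k}$. We ask how many of them are closed.

For exact $\sigma$ the answer involves the Ma\~n\'e critical value $c_u\in[0,\infty)$ of the universal cover. For $k>c_u$ every non-trivial free homotopy class contains a closed magnetic geodesic with energy $k$, see \cite{Con06}. For almost every $k\in(0,c_u)$ there are infinitely many closed magnetic geodesics with energy $k$, by \cite{AMMP17}. Asselle and Benedetti \cite{AB17} proved the latter conclusion for almost every $k\in(0,\tau_+(g,\sigma))$ when $\sigma$ is \emph{oscillating}, that is, when $f$ changes sign. Here $\tau_+(g,\sigma)$ is the Ta\u\i manov critical value, recalled in Section~\ref{s:tai}. It is finite, and it is zero if $\sigma$ is not oscillating. Other surfaces and Tonelli systems are treated in \cite{AB15,AABMT17,AM19}. Later, infinitely many closed magnetic geodesics on $\T^2$ were found for every sufficiently small energy \cite{AB22}.

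Much less is known when $\sigma$ is not exact and $k>\tau_+(g,\sigma)$. Suppose that $f>0$ and that either $g$ is flat or $k$ is small. Then the flow reduces to a Hamiltonian diffeomorphism of $\T^2$, as Arnold observed, and it has infinitely many periodic orbits \cite{FH03,GG09}. For a general pair $(g,\sigma)$, the best result we know of gives \emph{one} closed orbit on almost every level \cite{GK99}.

In this paper we remove both the assumption on the field and the bound on the energy from the theorem of \cite{AB17}.

\begin{theorem}\label{t:main}
Let $\sigma$ be any $2$-form on $(\T^2,g)$. For almost every $k\in(0,+\infty)$ there are infinitely many geometrically distinct closed magnetic geodesics with energy $k$.
\end{theorem}

In the new range of energies we can say more. A closed magnetic geodesic has \emph{class} $n\geq1$ if it is contractible and its velocity makes $n$ clockwise turns.

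\begin{theorem}\label{t:high}
Let $\sigma$ be non-exact. For almost every $k>\tau_+(g,\sigma)$, the level $E^{-1}(k)$ carries either infinitely many closed magnetic geodesics of class $1$, or a non-iterated one of class $n$ for every sufficiently large prime $n$.
\end{theorem}

This is a case of a statement about general Hamiltonians. Let $\T=\R/\Z$, let $\Gamma\subset\R^2$ be a lattice, and consider
\[
V=(\R^2/\Gamma)\times\T\times\R\ni(z,\theta,\rho),\qquad z=(x,y),\qquad \omega=dy\wedge dx+d\rho\wedge d\theta .
\]
A loop in $V$ has \emph{class} $n$ if it is freely homotopic to $t\mapsto(0,nt,0)$, $t\in\T$.

\begin{theorem}\label{t:ham}
Let $H:V\to\R$ be smooth, with $H\to\pm\infty$ uniformly as $\rho\to\pm\infty$. For almost every $k\in\R$, the level $H^{-1}(k)$ carries either infinitely many closed orbits of class $1$, or a non-iterated closed orbit of class $n$ for every sufficiently large prime $n$.
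\end{theorem}

One would like to replace ``almost every'' by ``every''. We do not know whether this is possible in Theorem~\ref{t:main}. Even the existence of one closed orbit on each level appears to be open, see \cite{GGM15,ABM26}. We show that it is impossible in Theorem~\ref{t:ham}, and we give a condition which rules out exceptional energies in the magnetic case.

\begin{theorem}\label{t:exc}\leavevmode
\begin{enumerate}[(i)]
\item There is a Hamiltonian as in Theorem~\ref{t:ham} which has a regular level with exactly four closed orbits.
\item The conclusion of Theorem~\ref{t:high} holds for every $k>\tau_+(g,\sigma)$ such that all magnetic geodesics with energy $k$ have conjugate points.
\end{enumerate}
\end{theorem}

\begin{remark}
If $H=\rho+G(\theta,z)$, then Theorem~\ref{t:ham} is the Conley conjecture for the two-torus \cite{FH03,Hin09}. The point here is that the level need not be a graph, so that there may be no return map. The closest earlier result for flows is the contact Conley conjecture of Ginzburg, G\"urel and Macarini \cite{GGM15}, which concerns index-admissible Reeb flows on prequantization bundles. Our levels are never of contact type, because $\omega$ is not exact on them. For \emph{generic} Hamiltonians on $\R^4$ and certain other four-manifolds, Prasad \cite{Pra24} found infinitely many closed orbits on almost every compact regular level.
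\end{remark}

The argument of \cite{AB17} starts from a local minimizer of the Lagrangian action, which need not exist above $\tau_+(g,\sigma)$. We show by duality that above this value the energy level encloses a symplectic section of $T^*\T^2$. The complement of the section is an open subset of $V$, and there the turning number becomes a homotopy class. As in \cite{GGM15}, this class plays the role of the order of iteration.

In each class $n$ we define a minimax value, using the finite-dimensional reduction of \cite{AZ80,CZ83}. We then prove that high iterates of an orbit of class $1$ cannot carry this value. In most cases this follows from index estimates, as in \cite{SZ92}. In the remaining case we adapt to energy levels Hingston's treatment of degenerate extrema \cite{Hin09}; see also \cite{Gin10,Maz13}. Finally, an argument in the spirit of Struwe \cite{Str90} and Hofer and Zehnder \cite{HZ94} shows that, if a level has no other orbits of class $n$, then the minimax value is not Lipschitz at that energy. By monotonicity, such energies form a null set.

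The paper is organized as follows.
\begin{itemize}
\item Section~\ref{s:tai} characterizes $\tau_+(g,\sigma)$ and reduces Theorem~\ref{t:high} to Theorem~\ref{t:ham}.
\item Section~\ref{s:minimax} introduces the action functional and the minimax values.
\item Section~\ref{s:local} studies the action near the iterates of an orbit of class $1$.
\item Section~\ref{s:elim} contains the elimination lemma.
\item Section~\ref{s:proof} completes the proofs of Theorems~\ref{t:ham} and~\ref{t:main}.
\item Section~\ref{s:exc} proves Theorem~\ref{t:exc}.
\end{itemize}

\section{The Ta\u\i manov critical value and symplectic sections}\label{s:tai}

For a compact, positively oriented subsurface $\Pi\subseteq\T^2$, with boundary of length $l(\partial\Pi)$, let
\[
\mathcal T_k(\Pi)=\sqrt{2k}\;l(\partial\Pi)+\int_\Pi\sigma .
\]
Following \cite{AB17}, $\tau_+(g,\sigma)$ is the supremum of those $k>0$ for which $\mathcal T_k$, or its analogue on some finite cover, takes a negative value. It is $0$ if there is no such $k$. In this section we assume that $\int_{\T^2}\sigma>0$.

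The next formula is a duality of max-flow min-cut type, cf.\ \cite{Stra83}. The exact case is treated in \cite{CMP04}, and the inequality $\leq$ is essentially contained in \cite[Section 4]{AB17}.

\begin{proposition}\label{p:dual}
We have
\[
\tau_+(g,\sigma)=\inf\big\{\tfrac12\|\beta\|_\infty^2\ \big|\ \beta\in\Omega^1(\T^2),\ \sigma+d\beta>0\big\}.
\]
\end{proposition}

\begin{proof}
If $\sigma+d\beta>0$ and $\|\beta\|_\infty\leq\sqrt{2k}$, then Stokes' theorem gives $\mathcal T_k(\Pi)\geq\int_\Pi(\sigma+d\beta)\geq0$ on every finite cover. This proves $\leq$.

Now let $\sqrt{2\tau_+(g,\sigma)}<\lambda<\Lambda$. Suppose that the convex set of functions $\{(\sigma+d\beta)/\mu_g\mid\|\beta\|_\infty\leq\Lambda\}$ misses the open cone of positive functions in $C^0(\T^2)$. By the Hahn--Banach theorem, there is a probability measure for which all these functions have non-positive integral. The distributional derivative of this measure is then a measure. So it has the form $u\mu_g$, with $u\geq0$ of bounded variation, and taking the supremum over $\beta$ gives
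\[
\int_{\T^2}u\sigma+\Lambda\Var(u)\leq0 .
\]
On the other hand $\int u\sigma+\lambda\Var(u)\geq0$. For smooth $u\geq0$ this follows from the coarea formula, by integrating $\mathcal T_{\lambda^2/2}(\{u\geq t\})\geq0$ over the regular values $t>0$. A general $u\geq0$ is an $L^1$-limit of smooth non-negative functions whose variations converge to $\Var(u)$. Hence $\Var(u)=0$. So $u$ is a positive constant and $\int\sigma\leq0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:high}, assuming Theorem~\ref{t:ham}]
Fix $k_1>\tau_+(g,\sigma)$ and choose $\beta$ with $\sigma+d\beta>0$ and $\frac12\|\beta\|^2_\infty<k_1$. By Moser's theorem we can identify $\T^2$ with $\R^2/\Gamma$, for a multiple $\Gamma$ of $\Z^2$, so that $\sigma+d\beta=dq_1\wedge dq_2$. Let $p_1,p_2$ be the components of $p-\beta_q$, and set
\[
y=q_1+p_2,\qquad x=q_2-p_1,\qquad p_2+ip_1=\sqrt{\rho/\pi}\;e^{2\pi i\theta}.
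\]
Then
\[
\omega_\sigma=dp_1\wedge dq_1+dp_2\wedge dq_2+dq_1\wedge dq_2=dy\wedge dx+dp_2\wedge dp_1=\omega .
\]
This identifies the complement of the graph of $\beta$ with $\{\rho>0\}\subset V$. For small $\eps$ we have $E<k_1$ on $\{0<\rho\leq\eps\}$. Hence there is $H$ as in Theorem~\ref{t:ham} with $H=E$ on $\{\rho\geq\eps\}$ and $H<k_1$ elsewhere.

For $k>k_1$ the levels $H^{-1}(k)$ and $E^{-1}(k)$ coincide. On them $p-s\beta\neq0$ for $s\in[0,1]$, so along a closed orbit $p_1+ip_2$ winds as $\dot q$ does. Thus the two notions of class agree, and the conclusion holds for almost every $k>k_1$. Now let $k_1$ decrease to $\tau_+(g,\sigma)$.
\end{proof}

\section{The action functional and the minimax values}\label{s:minimax}

We use the convention $\iota_{X_K}\omega=-dK$, and homology with coefficients in $\Z_2$. Fix $n\geq1$. We call a smooth $K:V\to\R$ \emph{admissible} if $K$ is constant for $\rho\ll0$ and $K-2n\rho$ is constant for $\rho\gg0$.

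After a shift of time, a loop of class $n$ can be written as $(z(t),nt+\alpha(t),\rho(t))$, where $z$ is a loop in $\R^2$ and $\alpha:\T\to\R$ has mean zero. We record it as
\[
u=(y+ix,\rho+i\alpha)=\sum_{j\in\Z}u_je^{2\pi ijt},\qquad\text{and set}\qquad\|u\|^2=\sum_j|j||u_j|^2 .
\]
Let $\E$ be the space of such $u$ with $\|u\|<\infty$. It splits as $\E^-\oplus\E^0\oplus\E^+$ according to the sign of $j$. The component $u^0\in\E^0\cong\R^3$ is the pair of means $(\bar z,\bar\rho)$. The action $\int(y\,dx+\rho\,d\theta-K\,dt)$ becomes
\[
\A(u)=Q(u)+\int_0^1W(t,u(t))\,dt,
\]
where
\[
Q(u)=\pi\sum_jj|u_j|^2,\qquad W(t,u)=n\rho-K(z,nt+\alpha,\rho).
\]
Its critical points are the $1$-periodic orbits of $K$ of class $n$. Indeed, the constraint on $\alpha$ only adds a constant $\lambda$ to the equation for $\dot\rho$. Then $\frac d{dt}K=\lambda\dot\theta$, and integration gives $\lambda=0$. We denote the set of critical values by $\Sigma_n(K)$.

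We recall the saddle point reduction \cite{AZ80,CZ83}. Let $\E_N=\E_N^-\oplus\E^0\oplus\E_N^+$ be the part of $\E$ with frequencies $|j|\leq N$, where $2\pi N>\sup|D_u^2W|$. For each $v\in\E_N$ there is a unique $w=w(v)$, with frequencies $|j|>N$ only, such that
\[
2\pi j\,w_j+\big(\nabla_u W(\cdot,v+w)\big)_j=0\qquad\text{for }|j|>N .
\]
The map $v\mapsto w(v)$ is smooth with values in $H^1$, and $\|\dot w\|_{L^2}\leq\sup|\nabla_u W|$. The function $a_N(v)=\A(v+w(v))$ is smooth, and $da_N(v)=d\A(v+w(v))|_{\E_N}$. So its critical points correspond to those of $\A$. The bound on $\dot w$ and the convexity of $\A$ in the frequencies $j>N$ give
\begin{equation}\label{e:red}
\|w(v)\|^2+|a_N(v)-\A(v)|\leq C_K/N,\qquad a_N(v)\leq\A(v+w^-(v)).
\end{equation}

We also need a standard index estimate \cite[Chapters 6 and 10]{Lon02}. Consider a $1$-periodic linear Hamiltonian system on $\R^{2e}$ with mean index $\Delta$. For large $N$, the reduction of its action to the frequencies $|j|\leq N$ is a quadratic form with
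\begin{equation}\label{e:ind}
2eN+\Delta\leq\ind\leq\ind+\nul\leq2e(N+1)+\Delta .
\end{equation}
If the system is hyperbolic, then $\nul=0$ and $\ind=e(2N+1)+\Delta$.

We regard $a_N$ as a function on $\X_N=\E_N/\Gamma$. Its gradient is bounded away from zero outside a compact set. For large $\|v\|$ this is due to $Q$. If $\|v\|$ is bounded and $|\bar\rho|$ is large, then $|\rho|$ is large along the whole loop $v+w(v)$, and $\partial a_N/\partial\bar\rho=\pm n$. So the Palais--Smale condition holds, and $\Sigma_n(K)$ is a compact null set by Sard's theorem.

Since $W\leq-n|\rho|+\mathrm{const}$, the function $a_N$ tends to $-\infty$ at infinity on
\[
L=(\E^0\oplus\E_N^-)/\Gamma,\qquad d:=\dim L=4N+3 .
\]
Hence the fundamental class of $L$ defines a class $[L]_c\in H_d(\X_N,\{a_N<c\})$ for each $c\in\R$. We set
\[
c_{n,N}(K)=\inf\{c\mid[L]_c=0\},\qquad c_n(K)=\limsup_{N\to\infty}c_{n,N}(K).
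\]
The \emph{critical groups} of an isolated critical point $v$ at level $c$ are
\[
C_*(a_N,v)=H_*\big(\{a_N<c\}\cup\{v\},\{a_N<c\}\big).
\]
They vanish outside the degrees between $\ind$ and $\ind+\nul$. They satisfy the K\"unneth formula, and they are constant along smooth homotopies in which $v$ is a uniformly isolated critical point \cite[Chapter I]{Cha93}. Let $\iota_v:C_d(a_N,v)\to H_d(\X_N,\{a_N<c\})$ be induced by inclusion.

\begin{lemma}\label{l:minimax}
Let $K,K'$ be admissible.
\begin{enumerate}[(i)]
\item $c_n(K)\in\Sigma_n(K)$, and $c_n(K)\geq n\rho_0-\max_{\{\rho=\rho_0\}}K$ for every $\rho_0\in\R$.
\item If $K\geq K'-b$ for a constant $b$, then $c_n(K)\leq c_n(K')+b$.
\item $c_n(K\circ\Psi)=c_n(K)$ for every compactly supported Hamiltonian diffeomorphism $\Psi$.
\item Suppose that $c=c_n(K)$ is isolated in $\Sigma_n(K)$ and that finitely many orbits have action $c$. Then for infinitely many $N$ one of the corresponding critical points $v$ has $\iota_v\neq0$.
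\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $P\subset\X_N$ consist of the loops for which $\rho\equiv\rho_0$ and $y+ix$ has only positive frequencies. It is a closed submanifold of codimension $d$. It meets $L$ transversely in exactly one point, since a real function $\alpha$ with only negative frequencies vanishes. Hence $[L]_c\neq0$ for $c\leq\inf_Pa_N$. On $P$ we have $Q\geq0$, so $\A\geq n\rho_0-\max_{\{\rho=\rho_0\}}K$ there. Moreover $[L]_c=0$ for $c>\max_La_N$. Thus $c_{n,N}(K)$ is finite, and it is a critical value by the deformation lemma. Both claims follow from \eqref{e:red} and the compactness of $\Sigma_n(K)$.

(ii) The actions satisfy $\A\leq\A'+b$, and we apply \eqref{e:red}.

(iii) Along a Hamiltonian isotopy $\Psi_s$ the null set $\Sigma_n(K\circ\Psi_s)$ does not change, while $c_n(K\circ\Psi_s)$ is continuous by (ii).

(iv) We have $c_{n,N}(K)=c$ for infinitely many $N$. For these $N$ we have $[L]_c\neq0$, since otherwise $[L]_{c'}=0$ for some $c'<c$, chains being compact. On the other hand $[L]_{c+\eps}=0$. So $[L]_c$ comes from $H_d(\{a_N<c+\eps\},\{a_N<c\})$. For small $\eps$ this group is the direct sum of the groups $C_d(a_N,v)$ at level $c$.
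\end{proof}

For a set $X$ with $\{\rho\leq-r\}\subset X\subset\{\rho\leq r\}$ for some $r$, define
\[
\kappa_n(X)=\inf\{c_n(K)\mid K\text{ admissible},\ K\leq0\text{ on }X\}.
\]
By Lemma~\ref{l:minimax} this number is finite and invariant under compactly supported Hamiltonian diffeomorphisms. It is clearly monotone under inclusion.

\begin{definition}
Let $H$ be as in Theorem~\ref{t:ham}. A regular value $k$ of $H$ is \emph{tame} if, for every $n\geq1$,
\[
\kappa_n(\{H\leq k+s\})-\kappa_n(\{H\leq k\})=O(s)\qquad\text{as }s\downarrow0 .
\]
\end{definition}

Almost every $k$ is tame, by Sard's theorem and because monotone functions are differentiable almost everywhere.

\section{Local properties of the orbits of class one}\label{s:local}

In this section and the next, $k$ is a regular value of $H$, and $H^{-1}(k)$ has only finitely many closed orbits $\gamma_1,\dots,\gamma_m$ of class $1$. They are embedded and pairwise disjoint. Part (ii) of the following normal form is a variant of the one in \cite{Hin09,Gin10}.

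\begin{lemma}\label{l:normal}
After composing $H$ with a compactly supported Hamiltonian diffeomorphism, we may assume the following for each $j$.
\begin{enumerate}[(i)]
\item The orbit $\gamma_j$ is a circle $\{z=z_j,\ \rho=\rho_j\}$. Near it, $H-k$ is a positive multiple of $\rho-\rho_j+G_\theta(z-z_j)$, where $G=G^j$ satisfies $G_\theta(0)=0$ and $dG_\theta(0)=0$.
\item Suppose that the linearized flow of $G$ at $0$ has mean index zero and unipotent time-one map. Then there is a germ $F:(\R^2,0)\to(\R,0)$ with an isolated critical point at $0$ and with the following property. For every $\eta>0$ there are a norm $z\mapsto|Az|$, with $A\in SL_2(\R)$, and a neighborhood of $0$ on which, in this norm,
\begin{equation}\label{e:star}
|DX_F|\leq\eta,\qquad|X_{G_\theta}-X_F|\leq\eta\,|X_F|\quad\text{for all }\theta\in\T .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Step 1.} Let $\rho_j=\int_{\gamma_j}(y\,dx+\rho\,d\theta)$, and choose distinct points $z_j$ outside the projections of all the orbits. We move the loops one at a time.

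In dimension four, $\gamma_j$ is joined to the circle $\{z=z_j,\rho=\rho_j\}$ by an isotopy $\gamma^s$ of embedded loops. After translating each $\gamma^s$ in the $\rho$-direction, $\int_{\gamma^s}(y\,dx+\rho\,d\theta)$ is constant. By parametric transversality, some Hamiltonian diffeomorphism supported near the other $m-1$ loops moves them off the two-dimensional trace of $\gamma^s$. Applying its inverse to $\gamma^s$, we may assume that the isotopy avoids these loops.

The covector field $-\iota_{\partial_s\gamma^s}\omega$ along $\gamma^s$ has integral zero. So it agrees there with the differential of a function supported near $\gamma^s$, which can be chosen to depend smoothly on $s$. The flow of this Hamiltonian extends the isotopy and fixes the other loops.

Along the resulting circles $X_H$ is a positive multiple of $\partial_\theta$, so $dH$ is a positive multiple of $d\rho$. The implicit function theorem gives (i).

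\textbf{Step 2.} Assume the hypothesis of (ii), with $z_j=0$ and $\rho_j=0$. Let $\phi_G^t$ be the local flow of $G$, and $\phi=\phi^1_G$. Define a vector field $X$ near $0$ by
\[
X\big(\tfrac12(z+\phi(z))\big)=\phi(z)-z .
\]
Since $\phi$ preserves area, $\det(I+\frac12DX)=\det(I-\frac12DX)$. So $X$ is divergence free, and $X=X_F$ for some $F$ with $F(0)=0$. The matrix $DX(0)$ is nilpotent. The zero of $X$ is isolated, since fixed points of $\phi$ give orbits of class $1$.

The germs $\psi_s=(\mathrm{id}+\frac s2X)\circ(\mathrm{id}-\frac s2X)^{-1}$ preserve area and join $\mathrm{id}$ to $\phi$. Their velocity field $Y_s$ is given by
\[
Y_s\big(z+\tfrac s2X(z)\big)=\big(I-\tfrac s2DX(z)\big)^{-1}X(z).
\]
Let $\phi_F^t$ be the flow of $X$. Let $\tau:[0,1]\to[0,1]$ be smooth, equal to $0$ near $0$ and to $1$ near $1$. The path $\phi_t=\phi_F^{t-\tau(t)}\circ\psi_{\tau(t)}$ also joins $\mathrm{id}$ to $\phi$. Its velocity field is
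\[
X+\dot\tau\,(\phi_F^{t-\tau})_*(Y_\tau-X).
\]
This field equals $X$ near $t=0$ and $t=1$. So it is $X_{G'_t}$ for a $1$-periodic Hamiltonian $G'$ with $G'_t(0)=0$.

Given a small $\eta$, nilpotency provides a norm as in the statement in which $|DX|\leq\eta$ near $0$. There $|Y_s-X|\leq C\eta|X|$. The flow $\phi_F^t$ preserves $X$, and its differential has norm at most $e^{\eta}$ for $|t|\leq1$. Hence $|X_{G'_t}-X|\leq C'\eta|X|$ near $0$, where $C'$ depends only on $\tau$. So $G'$ has the property required in (ii).

\textbf{Step 3.} It remains to replace $G$ by $G'$. Let $\Theta_t$ be a loop of area-preserving germs fixing $0$, generated by a Hamiltonian $P_t$ with $P_t(0)=0$. Then
\[
\Psi(z,\theta,\rho)=\big(\Theta_\theta(z),\ \theta,\ \rho-P_\theta(\Theta_\theta(z))\big)
\]
is symplectic near $\gamma_j$ and fixes $\gamma_j$ pointwise. For $\Theta_t=\phi_t\circ(\phi_G^t)^{-1}$ we have $G'_t=P_t+G_t\circ\Theta_t^{-1}$, so that $(\rho+G')\circ\Psi=\rho+G$.

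The paths $d\phi_t(0)=I+tDX(0)$ and $d\phi_G^t(0)$ have the same endpoints and the same mean index. So the loop $d\Theta_t(0)$ is contractible in $SL_2(\R)$. Therefore $\Theta_t$ can be contracted, first through $\Theta_t(sz)/s$ and then linearly. This joins $\Psi$ to the identity through symplectic germs which fix $\gamma_j$ pointwise. The closed $1$-forms generating this isotopy vanish along $\gamma_j$, so they are exact near it. Cutting off their primitives gives the required diffeomorphism.
\end{proof}

Using a partition of unity, we now fix a smooth function $R:V\to\R$ which is a positive multiple of $H-k$ and satisfies
\[
R=\rho\ \text{ for large }|\rho|,\qquad R=\rho-\rho_j+G^j_\theta(z-z_j)\ \text{ near }\gamma_j .
\]
If $K$ is admissible and equals $nR+R^2$ near $\gamma_j$, then the iterate $\gamma_j^n$ is a $1$-periodic orbit of $K$ with action $n\rho_j$. It corresponds to the critical point $v_j=(z_j,\rho_j)\in\E^0$ of $a_N$, and $w(v_j)=0$.

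\begin{lemma}\label{l:groups}
There is $n_1$, depending only on $R$, with the following property. Let $n\geq n_1$, let $K$ be as above, let $v_j$ be an isolated critical point, and let $N$ be large. If $C_d(a_N,v_j)\neq0$, then
\begin{enumerate}[(i)]
\item $C_d(a_N,v_j)\cong\Z_2$, and the Hessian of $a_N$ at $v_j$ has $\ind+\nul\leq d$;
\item $G^j_\theta(z)>0$ for all $\theta$ and all small $z\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Translate so that $v_j=0$. Near $u=0$ we have $W=W_1$, where
\[
W_s(t,u)=-nG_{nt+s\alpha}(z)-\big(\rho+sG_{nt+s\alpha}(z)\big)^2,\qquad s\in[0,1].
\]
So the Hessian of $a_N$ is the direct sum of two forms. The first is $\int(\rho\dot\alpha-\rho^2)$, which is non-degenerate of index $2N+1$. The second is the reduced action of the linearized flow of $G$ over time $n$. Let $\Delta$ be the mean index of this flow over time $1$. If $C_d\neq0$, the second form has $\ind\leq2N+2\leq\ind+\nul$. By \eqref{e:ind} we get $0\leq n\Delta\leq2$, which for large $n$ forces $\Delta=0$. The flow is not hyperbolic, as the second form would then be non-degenerate of index $2N+1$. In dimension two this leaves only the unipotent case. So Lemma~\ref{l:normal}(ii) applies, and \eqref{e:ind} gives the bound on $\ind+\nul$ in (i).

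We deform the action first through $Q+\int W_s$ and then through
\[
Q(u)-\int_0^1\big(\rho^2+snG_{nt}(z)\big)dt-(1-s)nF(\bar z),
\]
with $s$ going from $1$ to $0$ each time. We cut off the integrands away from $u=0$. For large $N$ this does not affect the germs of the reduced functions at $0$, and their critical points near $0$ give $C^0$-small solutions. We claim that $0$ is uniformly isolated.

In the first deformation put $\xi=\rho+sG_{nt+s\alpha}(z)$. With a Lagrange multiplier $\lambda$, the equations are
\[
\dot\alpha=2\xi,\qquad\dot z=(n+2s\xi)X_G,\qquad\dot\rho=\lambda-s(n+2s\xi)\,\partial_\theta G .
\]
They imply $\dot\xi=\lambda$. By periodicity $\xi$ is constant, and then $\xi=0$ and $\alpha=0$. In the second deformation we get $\rho=\alpha=0$ in the same way. In both cases it remains to consider small periodic solutions of
\[
\dot z=n\big(sX_{G_{nt}}(z)+(1-s)X_F(\bar z)\big),\qquad s\in[0,1].
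\]
Use \eqref{e:star} with $\eta<1/(4n+1)$. Let $\mu$ be the maximum of $|X_F|$ on $z(\T)\cup\{\bar z\}$. Then $|\dot z|\leq2n\mu$, so $|X_F(z(t))-X_F(\bar z)|\leq2n\eta\mu$. Integrating the equation gives $|X_F(\bar z)|\leq(2n+1)\eta\mu$. Hence $\mu\leq(4n+1)\eta\mu$, so $\mu=0$ and $z=0$. This proves the claim.

The final reduced function is the direct sum of $-nF(\bar z)$ and a non-degenerate form of index $4N+1$. Thus $C_d(a_N,0)\cong C_2(-F,0)$. This group is $\Z_2$ if $F$ has a local minimum at $0$, and it is zero otherwise. So $F$ has a local minimum, and (i) holds. Finally, apply \eqref{e:star} with $\eta=1/2$. In the corresponding metric, the negative gradient lines of $F$ which start near $0$ converge to $0$, and each $G_\theta$ strictly decreases along them. This gives (ii).
\end{proof}

\section{The elimination lemma}\label{s:elim}

We now show that the critical group which survives Lemma~\ref{l:groups} vanishes globally. The chain we use goes back to Hingston \cite{Hin09}. Its loops are small in $H^{1/2}$ but not uniformly small, so we first control their excursions. For $u\in\E$ let $\pi_u(t)=(z(t),\rho(t))\in\R^3$. We write $|B|$ for the measure of a set $B\subset\T$.

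\begin{lemma}\label{l:exit}
Let $r>0$, $B=\{|\pi_u|>2r\}$ and $B'=\{|\pi_u|>3r\}$. If $|B|\leq1/2$, then $|B'|\leq8\pi r^{-2}\|u\|^2\,|B|$.
\end{lemma}

\begin{proof}
Let $\ell=2|B|$. For each $t\in B'$, the set of $s\in[0,\ell]$ with $t+s\notin B$ has measure at least $\ell/2$. For such $s$ we have $|u(t+s)-u(t)|\geq r$. By Parseval's identity and the inequality $\sin^2x\leq|x|$,
\[
r^2|B'|\,\frac\ell2\leq\int_0^\ell\sum_j4\sin^2(\pi js)\,|u_j|^2\,ds\leq2\pi\ell^2\|u\|^2.\qedhere
\]
\end{proof}

\begin{lemma}\label{l:elim}
There are $n_0$ and $h_0>0$, depending only on $R$, with the following property. Let $n\geq n_0$, and let $K=\chi(R)$ be admissible, where
\begin{equation}\label{e:chi}
\begin{gathered}
\chi(s)=ns+s^2\ \text{ near }0,\qquad\chi(s)>ns\ \text{ for }s\neq0,\\
\chi(s)\geq ns+n(|s|-h_0)\ \text{ for all }s.
\end{gathered}
\end{equation}
If $v_j$ is an isolated critical point, then $\iota_{v_j}=0$ for all large $N$.
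\end{lemma}

\begin{proof}
It suffices to treat one $j$. Translate so that $v_j=0$, which makes its action $0$. We take $n_0\geq n_1$, and we may assume that the conclusions of Lemma~\ref{l:groups} hold.

\textbf{Step 1.} We estimate $\int W$ on small loops. Choose $r>0$ so that on $\{|(z,\rho)|\leq3r\}$ we have $R=\rho+G_\theta(z)$, and $G_\theta(z)>0$ unless $z=0$. For $0<\varsigma\leq3r$ let
\[
\delta(\varsigma)=\tfrac12\min\big\{G_\theta(z)+|R|\ \big|\ \theta\in\T,\ \varsigma\leq|(z,\rho)|\leq3r\big\}>0 .
\]
This function is non-decreasing. Let $C=\sup|\rho-R|$ and
\[
\mathcal U=\{u\in\E\mid|u^0|\leq\eps,\ \|u\|\leq3\eps\}.
\]
By Chebyshev's inequality and Lemma~\ref{l:exit}, we can fix $\eps\in(0,r)$ so small that
\begin{equation}\label{e:exit}
\big(C+\delta(2r)\big)|B'|\leq\tfrac12\delta(2r)|B|\qquad\text{for all }u\in\mathcal U.
\end{equation}
Set $h_0=\delta(\eps/2)$. None of these choices depends on $n$ or $\chi$.

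We have $W=n(\rho-R)-(\chi(R)-nR)$. So \eqref{e:chi} gives $W\leq nC$ everywhere and $W<0$ for $0<|(z,\rho)|\leq3r$. For $\varsigma\geq\eps/2$ it also gives
\[
W\leq-n(G+|R|-h_0)\leq-n\delta(\varsigma)\qquad\text{if }\varsigma\leq|(z,\rho)|\leq3r .
\]
For $u\in\mathcal U$, inequality \eqref{e:exit} now yields $\int_BW\leq-\frac n2\delta(2r)|B|$. Therefore
\begin{equation}\label{e:W}
\int_0^1W(t,u)\,dt\leq-\frac{nh_0}2\,\big|\{|\pi_u|>\eps/2\}\big|,
\end{equation}
and the integral is negative unless $\pi_u\equiv0$.

The set $\{u\in\mathcal U\mid\|\pi_u\|_{L^2}\geq\eps\}$ is compact in $L^2$. On it the measure of $\{|\pi_u|>\eps/2\}$ is positive and lower semicontinuous, so it is at least some $\nu>0$. We require that $n_0h_0\nu/2>\pi\eps^2$.

\textbf{Step 2.} Let $e_1(t)=(e^{2\pi it},0)\in\E^+$, and consider the $(d+1)$-cell
\[
D=\big\{v^0+se_1+v^-\ \big|\ s\geq0,\ |v^0|^2+s^2\leq\eps^2,\ \|v^-\|\leq2\eps\big\},
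\]
where $v^0\in\E^0$ and $v^-\in\E^-_N$. We claim that $a_N<0$ on $\partial D\setminus\{0\}$.

Take $N$ so large that $\|w(v)\|\leq\eps$ for all $v$. For $v\in D$ the loop $u=v+w^-(v)$ lies in $\mathcal U$, and by \eqref{e:red}
\[
a_N(v)\leq\pi s^2-\pi\|v^-\|^2+\int_0^1W(t,u)\,dt .
\]
If $\|v^-\|=2\eps$, this is negative. If $|v^0|^2+s^2=\eps^2$, then $\|\pi_u\|_{L^2}\geq\eps$, so $a_N(v)\leq\pi\eps^2-nh_0\nu/2<0$ by \eqref{e:W}. If $s=0$ and $v\neq0$, then $v^-\neq0$ or $\pi_u\not\equiv0$, and again $a_N(v)<0$. This proves the claim.

\textbf{Step 3.} By Step 2, the face $D_0=D\cap\{s=0\}$ defines a class $[D_0]\in C_d(a_N,0)$, and the chain $D$ shows that $\iota_0[D_0]=0$. Since $C_d(a_N,0)\cong\Z_2$, it remains to see that $[D_0]\neq0$.

Let $P^+$ be the positive eigenspace of the Hessian of $a_N$ at $0$. It has codimension at most $d$ by Lemma~\ref{l:groups}. The Hessian is non-positive on the $d$-dimensional space $T_0D_0$, so $P^+$ is a complement of $T_0D_0$. In a small ball $U$ around $0$ we have $a_N\geq0$ on $P^+$. By excision we get a map $C_d(a_N,0)\to H_d(U,U\setminus P^+)\cong\Z_2$, and it sends $[D_0]$ to the generator.
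\end{proof}

\section{The monotonicity argument and the proof of the Main Theorem}\label{s:proof}

\begin{proposition}\label{p:tame}
Let $k$ be a tame value of $H$, and suppose that $H^{-1}(k)$ has finitely many closed orbits of class $1$. Then for every large $n$ it has a closed orbit of class $n$ which is not an iterate of an orbit of class $1$.
\end{proposition}

\begin{proof}
Tameness is preserved by the diffeomorphism of Lemma~\ref{l:normal}. Let $R$, $n_0$ and $h_0$ be as above, and fix $n\geq n_0$. Suppose that $\gamma_1^n,\dots,\gamma_m^n$ are the only orbits of class $n$ on $H^{-1}(k)=R^{-1}(0)$.

Write $X_s=\{R\leq s\}$. For small $s>0$ we have $X_s\subset\{H\leq k+\mathrm{const}\cdot s\}$. So there is $\Lambda>0$ such that
\[
\kappa_n(X_s)\leq\kappa_n(X_0)+\Lambda s\qquad\text{for small }s>0 .
\]
Set $M=2\Lambda+n+2$ and $S=2n+2M$.

\textbf{Step 1.} For small $h>0$, every orbit of $R$ of class $n$ in $\{|R|\leq h\}$ with period at most $S$ has period exactly $n$. Indeed, as $h\to0$, any sequence of such orbits has a subsequence converging to an orbit of class $n$ on $R^{-1}(0)$. The limit is some $\gamma_j^n$, and near $\gamma_j$ the flow of $R$ satisfies $\dot\theta=1$. We fix such an $h\leq h_0$, small enough for the bound on $\kappa_n(X_{2h})$ to hold.

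\textbf{Step 2.} Choose an admissible $K'$ with $K'\leq0$ on $X_{2h}$ and $c_n(K')\leq\kappa_n(X_{2h})+h$. Then choose a smooth function $\chi$, equal to $ns+s^2$ near $0$, such that
\begin{itemize}
\item $\chi'=0$ on $(-\infty,-h]$, and $0\leq\chi'<n$ on $[-h,0)$;
\item $n<\chi'\leq2n$ on $(0,h]$;
\item $\chi'\geq2n$ on $[h,\infty)$, with equality near $\infty$;
\item $\chi(R)\geq K'-nh$.
\end{itemize}
The last condition holds on $X_{2h}$ because $\chi\geq-nh$. It holds elsewhere once $\chi$ is steep enough on $[h,2h]$.

Let $\zeta$ be smooth, with $0\leq\zeta'\leq2/h$, equal to $0$ on $(-\infty,h/4]$ and to $1$ on $[h,\infty)$. For $b\in[0,Mh]$ set $\chi_b=\chi+b\zeta$ and $K_b=\chi_b(R)$. Each $K_b$ is admissible and non-positive on $X_0$, and each $\chi_b$ satisfies \eqref{e:chi}.

A $1$-periodic orbit of $K_b$ of class $n$ lies on a level $\{R=s\}$, and it is an orbit of $R$ of period $\chi_b'(s)>0$. If $s\leq h$, then $|s|\leq h$ and this period is at most $S$. By Step 1 the period is $n$, so $s=0$ and the orbit is some $\gamma_j^n$. If $s>h$, the orbit is also an orbit of $K_0$, and its action is lowered by $b$. Hence
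\[
\Sigma_n(K_b)\subset\{n\rho_1,\dots,n\rho_m\}\cup\big(\Sigma_n(K_0)-b\big).
\]

\textbf{Step 3.} Suppose that $c_n(K_b)\notin\Sigma_n(K_0)-b$ for some $b$. Then $c_n(K_b)$ is isolated in $\Sigma_n(K_b)$, and the orbits with this action are among the $\gamma_j^n$. In this situation Lemma~\ref{l:minimax}(iv) contradicts Lemma~\ref{l:elim}.

So the continuous function $b\mapsto c_n(K_b)+b$ takes values in the null set $\Sigma_n(K_0)$, and it is therefore constant. It follows that
\begin{align*}
\kappa_n(X_0)\leq c_n(K_{Mh})&=c_n(K_0)-Mh\leq c_n(K')+nh-Mh\\
&\leq\kappa_n(X_0)+(2\Lambda+1+n-M)h=\kappa_n(X_0)-h,
\end{align*}
which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:ham}]
Almost every $k$ is tame. Since $\pi_1(V)\cong\Z^3$, an orbit of prime class is either non-iterated or an iterate of an orbit of class $1$. So the theorem follows from Proposition~\ref{p:tame}.
\end{proof}

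This also completes the proof of Theorem~\ref{t:high}.

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $\sigma$ be non-exact. Theorem~\ref{t:high} covers almost every $k>\tau_+(g,\sigma)$. If $\tau_+(g,\sigma)>0$, then $\sigma$ is oscillating, and \cite[Theorem 1.1]{AB17} covers almost every smaller $k$. If $\sigma$ is exact, then \cite{AMMP17} covers almost every $k<c_u$. For $k>c_u$, each of the infinitely many primitive free homotopy classes contains a closed magnetic geodesic with energy $k$.
\end{proof}

\section{The exceptional energies}\label{s:exc}

The following example uses a mirror cancellation, as in Wilson's plug and in the twisted plugs of G.~Kuperberg \cite{Kup96}. For a smooth energy level in $\R^4$ with no closed orbit at all, see \cite{GMPR26}.

\begin{proof}[Proof of Theorem~\ref{t:exc}(i)]
Take $\Gamma=\Z^2$. Let $\psi(y,\theta)$ be the real root $s$ of $s^3+\theta^2s=y$. The function $\psi$ is continuous on $\R^2$ and smooth away from the origin. It satisfies $|\psi|\leq|y|/\theta^2$ and $\psi(l^3y,l\theta)=l\psi(y,\theta)$ for $l\neq0$. Therefore
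\[
\int_\R\psi(y,\theta)^2\,d\theta=J|y|
\]
for a constant $J\in(0,\infty)$. Let $\zeta$ be a cut-off function supported in $(-\frac14,\frac14)$ and equal to $1$ near $0$. The integral $\int_\R(1-\zeta(\theta))\psi^2d\theta$ is smooth in $y$, as one sees by writing $\psi=\theta\,\psi(y/\theta^3,1)$.

Choose $b$ such that $bJ$ is irrational, and set
\begin{align*}
G_\pm(y,\theta)&=\zeta(\theta)\,(\psi\pm b\psi^2)(y,\theta)-\zeta(\theta-\tfrac12)\,\psi(y,\theta-\tfrac12),\\
G_0(y,\theta)&=\zeta(y)\,G_+(y,\theta)+\zeta(y-\tfrac12)\,G_-(y-\tfrac12,\theta).
\end{align*}
We view $G_0$ as a function on $\T\times\T$. The terms linear in $\psi$ cancel on integration in $\theta$. So $\int_\T G_0\,d\theta$ differs from $bJ\operatorname{dist}(y,\Z)$ by a smooth function of $y$. Subtracting this function from $G_0$, we obtain $G$ with
\[
\int_\T G(y,\theta)\,d\theta=bJ\operatorname{dist}(y,\Z).
\]

The function $G$ is smooth except at the four points where $y,\theta\in\{0,\frac12\}$. Nevertheless $Y=\{\rho=G(y,\theta)\}\subset V$ is a smooth hypersurface. Indeed, over a neighborhood of $(0,0)$ it is parametrized by $(x,\theta,s)$, with
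\[
y=s^3+\theta^2s,\qquad\rho=s+bs^2+(\text{a smooth function of }y).
\]
The other three points are similar. Along the four circles lying over these points, $TY=\ker dy$. The hypersurface $Y$ separates the two ends of $V$. So it is a regular level of a Hamiltonian as in Theorem~\ref{t:ham}, which we may take independent of $x$. Then $y$ is a first integral, and the four circles are closed orbits.

Away from these circles the flow is given, up to a change of time, by $\dot\theta=1$ and $\dot x=-\partial_yG$. If $y\notin\{0,\frac12\}$, then $x$ changes by the irrational number $\pm bJ$ during each turn of $\theta$, so the orbit is not closed. If $y\in\{0,\frac12\}$, then $\theta$ is strictly increasing and cannot reach $0$ or $\frac12$, so again the orbit is not closed.
\end{proof}

For part (ii), recall that two points of an orbit are \emph{conjugate} if the linearized flow between them sends a non-zero vertical vector to a vertical vector. The idea of bounding the period by the index is taken from \cite{BT98,GG09,Ass24}.

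\begin{proof}[Proof of Theorem~\ref{t:exc}(ii)]
Let $H$ be the Hamiltonian of Section~\ref{s:tai}, with $k_1<k$. We modify it far from $H^{-1}(k)$ so that $H=\rho$ for large $|\rho|$. By Proposition~\ref{p:tame} it suffices to show that $k$ is tame. Fix $n\geq1$.

\textbf{Step 1.} An orbit segment with a pair of conjugate points in its interior has positive Morse index for the Lagrangian action on the universal cover, with fixed endpoints and fixed time. This is an open condition. By compactness there are $\ell>0$ and an open interval $I\ni k$ such that every segment of duration $\ell$ and energy in $I$ has positive index. So a closed orbit of period $T$ and energy in $I$ has mean Morse index at least $T/\ell$. This number is the mean index of the linearized flow in the coordinates $(q,p)$ \cite{Dui76}.

For an orbit of class $n$, passing to the coordinates of $V$ changes the mean index by $2n$. Replacing $H$ by a function $K$ of $H$ rescales time and composes the linearized flow with a commuting unipotent shear, which does not change the mean index. Now apply \eqref{e:ind} with $e=2$, and note that the constraint on $\alpha$ lowers the index by at most $1$. The corresponding critical point of $a_N$ has index at least $4N+T/\ell-2n-1$. If this index is at most $d$, then
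\[
T\leq S:=(2n+4)\ell .
\]

\textbf{Step 2.} Let $\zeta:\R\to[0,1]$ be smooth, supported in $I$ and equal to $1$ near $k$. Fix $s_0>0$ such that $s_0|\zeta'|\leq\frac12$ and $\zeta=1$ on $[k,k+s_0]$. Let $\eps>0$. By Lemma~\ref{l:minimax}(ii) there is a non-decreasing $\chi$, vanishing on $(-\infty,k]$, such that $\chi(H)$ is admissible and
\[
c_n(\chi(H))\leq\kappa_n(\{H\leq k\})+\eps .
\]
For $s\in[0,s_0]$, the Hamiltonian $K_s=\chi(H-s\zeta(H))$ vanishes on $\{H\leq k+s\}$. Let $a_{N,s}$ be its reduced action. At a critical point, $\partial_sa_{N,s}=-\partial_sK_s$. This vanishes if the energy is not in $I$, and it is at most $2T$ if the orbit has $H$-period $T$. By Step 1, $\partial_sa_{N,s}\leq2S$ at every critical point of index at most $d$.

Perturb the family $a_{N,s}$ on a compact set so that, for all but finitely many $s$, it consists of Morse functions with distinct critical values. Between the exceptional parameters, the minimax value follows a smooth branch of critical points of index $d$. As the perturbation tends to zero in $C^2$, such points accumulate only at critical points of index at most $d$. Hence $c_{n,N}(K_s)\leq c_{n,N}(K_0)+2Ss$. Letting $N\to\infty$ and then $\eps\to0$, we obtain
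\[
\kappa_n(\{H\leq k+s\})\leq\kappa_n(\{H\leq k\})+2Ss\qquad\text{for }s\in[0,s_0].\qedhere
\]
\end{proof}

\begin{thebibliography}{AABMT17}

\bibitem[AABMT17]{AABMT17} A.~Abbondandolo, L.~Asselle, G.~Benedetti, M.~Mazzucchelli, and I.~A. Taimanov, \emph{The multiplicity problem for periodic orbits of magnetic flows on the 2-sphere}, Adv. Nonlinear Stud. \textbf{17} (2017), 17--30.

\bibitem[AMMP17]{AMMP17} A.~Abbondandolo, L.~Macarini, M.~Mazzucchelli, and G.~P. Paternain, \emph{Infinitely many periodic orbits of exact magnetic flows on surfaces for almost every subcritical energy level}, J. Eur. Math. Soc. \textbf{19} (2017), 551--579.

\bibitem[AZ80]{AZ80} H.~Amann and E.~Zehnder, \emph{Nontrivial solutions for a class of nonresonance problems and applications to nonlinear differential equations}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{7} (1980), 539--603.

\bibitem[AB15]{AB15} L.~Asselle and G.~Benedetti, \emph{Infinitely many periodic orbits in non-exact oscillating magnetic fields on surfaces with genus at least two for almost every low energy level}, Calc. Var. Partial Differential Equations \textbf{54} (2015), 1525--1545.

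\bibitem[AB17]{AB17} L.~Asselle and G.~Benedetti, \emph{On the periodic motions of a charged particle in an oscillating magnetic field on the two-torus}, Math. Z. \textbf{286} (2017), 843--859; arXiv:1510.00152.

\bibitem[AB22]{AB22} L.~Asselle and G.~Benedetti, \emph{Non-resonant circles for strong magnetic fields on surfaces}, Ann. H. Lebesgue \textbf{5} (2022); arXiv:2104.06733.

\bibitem[AM19]{AM19} L.~Asselle and M.~Mazzucchelli, \emph{On Tonelli periodic orbits with low energy on surfaces}, Trans. Amer. Math. Soc. \textbf{371} (2019), 3001--3048.

\bibitem[Ass24]{Ass24} V.~Assenza, \emph{Magnetic curvature and existence of a closed magnetic geodesic on low energy levels}, Int. Math. Res. Not. (2024).

\bibitem[ABM26]{ABM26} V.~Assenza, G.~Benedetti, and L.~Macarini, \emph{Periodic magnetic geodesics with every low energy: existence and localization}, arXiv:2609.21931.

\bibitem[BT98]{BT98} A.~Bahri and I.~A. Taimanov, \emph{Periodic orbits in magnetic fields and Ricci curvature of Lagrangian systems}, Trans. Amer. Math. Soc. \textbf{350} (1998), 2697--2717.

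\bibitem[Cha93]{Cha93} K.-C. Chang, \emph{Infinite dimensional Morse theory and multiple solution problems}, Birkh\"auser, 1993.

\bibitem[CZ83]{CZ83} C.~Conley and E.~Zehnder, \emph{The Birkhoff--Lewis fixed point theorem and a conjecture of V.~I. Arnold}, Invent. Math. \textbf{73} (1983), 33--49.

\bibitem[Con06]{Con06} G.~Contreras, \emph{The Palais--Smale condition on contact type energy levels for convex Lagrangian systems}, Calc. Var. Partial Differential Equations \textbf{27} (2006), 321--395.

\bibitem[CMP04]{CMP04} G.~Contreras, L.~Macarini, and G.~P. Paternain, \emph{Periodic orbits for exact magnetic flows on surfaces}, Int. Math. Res. Not. (2004), 361--387.

\bibitem[Dui76]{Dui76} J.~J. Duistermaat, \emph{On the Morse index in variational calculus}, Adv. Math. \textbf{21} (1976), 173--195.

\bibitem[FH03]{FH03} J.~Franks and M.~Handel, \emph{Periodic points of Hamiltonian surface diffeomorphisms}, Geom. Topol. \textbf{7} (2003), 713--756.

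\bibitem[Gin10]{Gin10} V.~L. Ginzburg, \emph{The Conley conjecture}, Ann. of Math. (2) \textbf{172} (2010), 1127--1180.

\bibitem[GG09]{GG09} V.~L. Ginzburg and B.~Z. G\"urel, \emph{Periodic orbits of twisted geodesic flows and the Weinstein--Moser theorem}, Comment. Math. Helv. \textbf{84} (2009), 865--907.

\bibitem[GGM15]{GGM15} V.~L. Ginzburg, B.~Z. G\"urel, and L.~Macarini, \emph{On the Conley conjecture for Reeb flows}, Internat. J. Math. \textbf{26} (2015); arXiv:1407.1773.

\bibitem[GK99]{GK99} V.~L. Ginzburg and E.~Kerman, \emph{Periodic orbits in magnetic fields in dimensions greater than two}, Contemp. Math. \textbf{246} (1999); arXiv:math/9902148.

\bibitem[GMPR26]{GMPR26} \'A.~Gonz\'alez-Prieto, E.~Miranda, D.~Peralta-Salas, and I.~Ramos, \emph{A smooth counterexample to the Hamiltonian Seifert conjecture in dimension four}, arXiv:2612.39742.

\bibitem[Hin09]{Hin09} N.~Hingston, \emph{Subharmonic solutions of Hamiltonian equations on tori}, Ann. of Math. (2) \textbf{170} (2009), 529--560.

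\bibitem[HZ94]{HZ94} H.~Hofer and E.~Zehnder, \emph{Symplectic invariants and Hamiltonian dynamics}, Birkh\"auser, 1994.

\bibitem[Kup96]{Kup96} G.~Kuperberg, \emph{A volume-preserving counterexample to the Seifert conjecture}, Comment. Math. Helv. \textbf{71} (1996), 70--97.

\bibitem[Lon02]{Lon02} Y.~Long, \emph{Index theory for symplectic paths with applications}, Birkh\"auser, 2002.

\bibitem[Maz13]{Maz13} M.~Mazzucchelli, \emph{Symplectically degenerate maxima via generating functions}, Math. Z. \textbf{275} (2013), 715--739.

\bibitem[Pra24]{Pra24} R.~Prasad, \emph{High-dimensional families of holomorphic curves and three-dimensional energy surfaces}, arXiv:2405.01106.

\bibitem[SZ92]{SZ92} D.~Salamon and E.~Zehnder, \emph{Morse theory for periodic solutions of Hamiltonian systems and the Maslov index}, Comm. Pure Appl. Math. \textbf{45} (1992), 1303--1360.

\bibitem[Stra83]{Stra83} G.~Strang, \emph{Maximal flow through a domain}, Math. Programming \textbf{26} (1983), 123--143.

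\bibitem[Str90]{Str90} M.~Struwe, \emph{Existence of periodic solutions of Hamiltonian systems on almost every energy surface}, Bol. Soc. Brasil. Mat. \textbf{20} (1990), 49--58.

\end{thebibliography}

\end{document}
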